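# Sections of Rationally Connected Families by Counting Parameters

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Preliminaries and two constructions
3. Proof of the main theorem
4. An example

## 1. Introduction

### 1.1. Statement of results

Our ground field is $\mathbb C$. By the Lefschetz principle, any algebraically closed field of characteristic $0$ would do.

A smooth projective variety is *rationally connected* when a general pair of its points lies on a connected chain of rational curves. Kollár, Miyaoka and Mori [KMM] asked whether every one-parameter family of such varieties has a section, as Tsen's theorem guarantees for hypersurfaces of low degree. Graber, Harris and Starr [GHS] showed that it does. The purpose of this paper is to give a short proof of their theorem.

**Theorem 1.1.** *Let $X$ be a smooth projective variety, $B$ a smooth projective curve, and $\pi:X\to B$ a morphism whose general fiber is rationally connected. Then $\pi$ admits a section.*

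Passing to a smooth projective model gives the equivalent arithmetic statement.

**Theorem 1.2.** *A smooth, projective, geometrically rationally connected variety over the function field of a complex curve has a rational point.*

The consequences drawn in [GHS, §1.1] follow as they do there. For instance, a variety fibered in rationally connected varieties over a rationally connected base is rationally connected.

The proof runs as follows. Suppose that a curve $D\subset B\times\mathbb P^1$, with equation
$$c_0+c_1w+\dots+c_dw^d=0,$$
maps to $X$ over $B$. We try to vary the single coefficient $c_1$ and carry the map along. If $c_1$ can move at all, it can move off to infinity. One root $w$ then separates from the others, and this root gives a section. So it is enough to have more parameters in $c_1$ than there are obstructions to deforming the map. Using one rational curve in the geometric generic fiber, we show that the number of obstructions can be kept bounded while the number of parameters grows.

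### 1.2. Relation to earlier proofs

The argument of [GHS] attaches rational curves to a multisection and smooths the union, both to make its normal bundle positive and to create branch points with chosen monodromy. A first degeneration, in the space of stable maps, removes the ramification forced by multiple components of fibers. A second, based on the irreducibility of Hurwitz space, splits off a section.

The closest precedents for our proof are the algebraic proof of de Jong and Starr [dJS], which also covers positive characteristic, and Starr's account [S]. They replace the topology by an explicit algebraic degeneration of covers. The idea of moving a curve in $B\times\mathbb P^1$ toward one that contains a section comes from there. These proofs still attach and smooth rational curves, and they still have to control the cover at the nonreduced fibers.

We remove both of these steps.

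* **No curves are attached or smoothed.** We take a very free curve that meets all its Galois conjugates, and substitute a rational function of large degree for its parameter. This one substitution gives a map from the singular curve $D$, whatever its singularities, together with the vanishing of $H^1$ that we need.
* **The singular fibers need no separate construction.** They do obstruct deformations, but the chain rule bounds their contribution by a constant, and we simply outnumber it.

No moduli of curves or covers appear, no general position argument is needed, and the genus of $B$ plays no role.

Several other ideas are borrowed. The overall plan of deforming a multisection until it breaks is that of [GHS]. Lemma 2.4 is a form of Mori's dimension estimate [M], [K1, I.2]. Conjugate rational curves through a common point were used by Kollár [K2]. Prescribing jets of sections in smooth fibers is the subject of [HT], although we need to do this only for rational functions on a curve. There is also a recent analytic approach to constructing sections [DGX], [W]. The first of these papers concerns smooth morphisms, and the second uses Theorem 1.1 at the singular fibers.

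## 2. Preliminaries and two constructions

We keep the following assumptions throughout.

**Hypotheses 2.1.** *$\pi:X\to B$ is a surjective morphism of smooth connected projective varieties, $B$ is a curve with function field $K$, and the general fiber of $\pi$ is rationally connected of positive dimension.*

If the general fiber is a point, there is nothing to prove. Since $X$ is projective, a section of $\pi$ is the same as a $K$-point of the generic fiber $X_K$.

Rational connectedness will enter only through the following standard reformulation of the definition, which all the earlier proofs also use ([KMM], [K1, IV.3.9 and IV.3.10]).

**Fact 2.2.** *Let $Y$ be a smooth projective rationally connected variety over an uncountable algebraically closed field of characteristic $0$. Every finite set of points of $Y$ lies in the image of a morphism $\phi:\mathbb P^1\to Y$ that is very free, meaning that $\phi^*T_Y\otimes\mathcal O(-1)$ is globally generated.*

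This applies to the geometric generic fiber $X_{\overline K}$. Indeed, $\pi$ is defined over a countable field, so a suitable field isomorphism $\overline K\cong\mathbb C$ identifies $X_{\overline K}$ with a very general fiber.

We now name the number that counts obstructions.

**Definition 2.3.** Let $D$ be a projective curve with a morphism $\rho:D\to B$, and let $f:D\to X$ be a $B$-morphism, so that $\pi f=\rho$. Write $E_f$ and $Q_f$ for the kernel and cokernel of
$$d\pi:f^*T_X\longrightarrow\rho^*T_B .$$
The *defect* of $f$ is
$$\delta(f)=h^1(D,E_f)+h^0(D,Q_f).$$

Let $\{D_v\}_{v\in V}$ be a flat projective family of curves over a smooth variety $V$, with a morphism $\rho$ from its total space to $B$. The pairs $(v,f)$, where $f:D_v\to X$ is a $B$-morphism, are parametrized by a scheme $H$ locally of finite type over $V$. It is the closed subscheme of the relative Hom scheme [K1, I.1.10] defined by $\pi f=\rho$.

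The next lemma is standard. We include the proof because $\pi$ need not be smooth along the image of $f$.

**Lemma 2.4.** *If $(0,f)\in H$ and $\delta(f)<\dim V$, then $H$ contains an integral curve on which the projection to $V$ is nonconstant.*

*Proof.* Put $D=D_0$. Let $\mathbb H^1$ be the first hypercohomology group of the complex $f^*T_X\to\rho^*T_B$, placed in degrees $0$ and $1$. The exact sequence
$$0\to H^1(D,E_f)\to\mathbb H^1\to H^0(D,Q_f)\to0$$
shows that $\dim\mathbb H^1=\delta(f)$.

We first check that $\mathbb H^1$ is an obstruction space. Let $A'\to A$ be a surjection of Artin local $\mathcal O_{V,0}$-algebras with residue field $\mathbb C$, whose kernel $J$ is killed by the maximal ideal. Let $f_A:D_A\to X$ be a $B$-morphism extending $f$. Since $X$ is smooth over $\mathbb C$, the map $f_A$ extends to morphisms $f_i$ on the members of an affine open cover of $D_{A'}$. These need not be $B$-morphisms.

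The differences $f_j-f_i$ are local sections of $f^*T_X\otimes J$, and the differences $\pi f_i-\rho$ are local sections of $\rho^*T_B\otimes J$. Together they form a Čech $1$-cocycle of the complex tensored with $J$. Changing the $f_i$ changes this cocycle by an arbitrary coboundary. So its class in $\mathbb H^1\otimes J$ vanishes exactly when $f_A$ extends to a $B$-morphism on $D_{A'}$. The class is compatible with passing to quotients of $J$.

Now we count equations. Let $e$ be the embedding dimension of the fiber $H_0$ at $f$, and write
$$\widehat{\mathcal O}_{H,(0,f)}=R/I,\qquad R=\widehat{\mathcal O}_{V,0}[[z_1,\dots,z_e]],\qquad I\subset\mathfrak m^2+\mathfrak m_{V,0}R,$$
where $\mathfrak m$ is the maximal ideal of $R$. For large $k$, the Artin–Rees lemma identifies the kernel of
$$A'=R/(\mathfrak mI+\mathfrak m^k)\longrightarrow A=R/(I+\mathfrak m^k)$$
with $J=I/\mathfrak mI$. The obstruction to lifting the tautological $A$-point of $H$ lies in $\mathbb H^1\otimes J'$ for some subspace $J'\subset J$ of dimension at most $\delta(f)$. The point therefore lifts to $A'/J'$.

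The lift is an $\widehat{\mathcal O}_{V,0}$-algebra map $R\to A'/J'$ that kills $I$ and agrees with the natural projection modulo $J$. Because $\mathfrak mJ=0$, the two maps agree on $\mathfrak m^2+\mathfrak m_{V,0}R$, and hence on $I$. Thus $J=J'$, and $I$ is generated by at most $\delta(f)$ elements. It follows that
$$\dim_{(0,f)}H\ \ge\ \dim V+e-\delta(f)\ >\ e\ \ge\ \dim_fH_0 .$$
So some integral curve in $H$ passes through $(0,f)$ and is not contained in $H_0$. $\square$

Every line bundle on $B\times\mathbb P^1$ has the form $M\boxtimes\mathcal O(d)$, with $M$ a line bundle on $B$. Here is our criterion for the existence of a section.

**Proposition 2.5.** *Let $D\in|M\boxtimes\mathcal O(d)|$ be an integral curve with $d\ge1$. If there is a $B$-morphism $f:D\to X$ with $\delta(f)<h^0(B,M)$, then $\pi$ has a section.*

*Proof.* Put $V=H^0(B,M)$. In an affine coordinate $w$ on $\mathbb P^1$, the equation of $D$ is
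$$F(w)=c_0+c_1w+\dots+c_dw^d,\qquad c_j\in V.$$
If $c_0=0$, then $D=B\times\{0\}$ and $f$ is a section. Otherwise $F(w)+vw$ is a nonzero section of $M\boxtimes\mathcal O(d)$ for every $v\in V$. Its zero schemes $D_v$ then form a flat projective family over $V$, with $D_0=D$.

Lemma 2.4 gives an integral curve in $H$ on which $v$ is nonconstant. Since $V$ is an affine space, $v$ has a pole at some point of the smooth projective model of this curve. Expanding in a local parameter $t$ at that point gives a $\mathbb C((t))$-point of $H$. It consists of a series
$$v=t^{-n}(v_0+v_1t+\cdots),\qquad n>0,\quad v_i\in V,\quad v_0\ne0,$$
and a $B$-morphism $D_v\to X$.

Trivialize $M$ at the generic point of $B$, so that $V\subset K$. The polynomial
$$t^n\bigl(F(w)+vw\bigr)\in K[[t]][w]$$
reduces modulo $t$ to $v_0w$, which has a simple root. By Hensel's lemma it has a root in $K[[t]]$. This root defines a $K((t))$-point of $D_v$ lying over the natural map $\operatorname{Spec}K((t))\to B$. Its image in $X$ is a $K((t))$-point of the projective $K$-variety $X_K$.

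Scale the homogeneous coordinates of this point so that they lie in $K[[t]]$ and are not all divisible by $t$. Setting $t=0$ gives a $K$-point of $X_K$. $\square$

It remains to find such a pair $D$ and $f$. All the curves we consider will have the same normalization.

**Definition 2.6.** Let $\mu:C\to B$ be a finite morphism from a smooth connected projective curve, and let $\Sigma\subset B$ be a finite set. A *pinching of $C$ away from $\Sigma$* is a factorization
$$C\xrightarrow{\ \nu\ }D\xrightarrow{\ \rho\ }B$$
of $\mu$ in which $D$ is an integral projective curve, $\nu$ is its normalization, and $D$ is smooth at all points over $\Sigma$.

Both constructions below use one elementary remark:

$(*)$ *A smooth connected projective curve has rational functions of arbitrarily large degree that are regular along a given finite subscheme and have a prescribed restriction to it.*

This follows from the approximation theorem for valuations, by prescribing in addition a pole of high order at one further point.

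### 2.1. The first construction: maps of bounded defect

**Proposition 2.7.** *There are a cover $\mu:C\to B$ as above, a nonempty finite set $\Sigma\subset B$ and an integer $r$ such that every pinching $D$ of $C$ away from $\Sigma$ admits a $B$-morphism $f:D\to X$ with $\delta(f)\le r$.*

*Proof.* **Step 1: the choice of $C$, $\Sigma$ and $r$.** Take any integral closed curve $Z\subset X$ dominating $B$. Let $x_1,\dots,x_m\in X_K(\overline K)$ be all the points of its geometric generic fiber. By Fact 2.2 we can choose

* a morphism $\phi:\mathbb P^1_{\overline K}\to X_{\overline K}$,
* elements $a_1,\dots,a_m\in\overline K$ with $\phi(a_i)=x_i$, and
* sections $\theta_1,\dots,\theta_N$ generating $\phi^*T_{X_{\overline K}}\otimes\mathcal O(-1)$.

These data are defined over a finite extension $L$ of $K$. Let $\mu:C\to B$ be the corresponding cover, and let $r$ be the degree of its ramification divisor.

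We may now regard $\phi$ as a rational map $C\times\mathbb P^1\dashrightarrow X$ over $B$, the $a_i$ as rational functions on $C$, and the $x_i$ as $B$-morphisms $C\to Z$. Since $Z\times_BC$ is flat over $C$, each of its components dominates $C$, and so is the graph of some $x_i$. Hence, for every $p\in C$,
$$\{x_1(p),\dots,x_m(p)\}\ \text{ is the whole fiber of $Z$ over }\mu(p).\tag{1}$$

Choose a nonempty finite set $\Sigma$ so large that, over $B\setminus\Sigma$, the map $\pi$ is smooth, $Z\to B$ is étale, $\phi$ is a morphism, and the $a_i$ are regular.

Every rational function $u\in L$ determines a $B$-morphism
$$s_u:C\to X,\qquad s_u(p)=\phi(p,u(p)).$$
The formula holds away from $\mu^{-1}(\Sigma)$, and the map extends because $X$ is projective. Note that $s_{a_i}=x_i$.

**Step 2: making $s_u$ factor through $D$.** Let $D$ be a pinching of $C$ away from $\Sigma$. The sheaf $\mu_*\mathcal O_C/\rho_*\mathcal O_D$ has finite support disjoint from $\Sigma$. It is therefore killed by the ideal of some effective divisor $\Delta\subset B\setminus\Sigma$. With $\Gamma=\mu^*\Delta$, this gives
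$$\mathcal O_B+\mu_*\mathcal O_C(-\Gamma)\ \subset\ \rho_*\mathcal O_D.\tag{2}$$

Since $Z$ is finite and étale over $B\setminus\Sigma$, there is a $B$-morphism $\sigma:\Delta\to Z$. For each point $p$ of $\Gamma$, use (1) to choose an index $i(p)$ with $x_{i(p)}(p)=\sigma(\mu(p))$. By étaleness, $x_{i(p)}$ and $\sigma\mu$ agree on the whole connected component $\Gamma_p$ of the finite scheme $\Gamma$.

By $(*)$, there are functions $u$ of arbitrarily large degree with
$$u|_{\Gamma_p}=a_{i(p)}|_{\Gamma_p}\qquad\text{for all }p\in\Gamma.$$
For any such $u$ we have $s_u|_\Gamma=\sigma\mu|_\Gamma$.

In particular, for $b\in\Delta$, the map $s_u$ sends all of $\mu^{-1}(b)$ to the point $\sigma(b)$. If $\xi$ is a function on an affine neighborhood of $\sigma(b)$, then near $\mu^{-1}(b)$ the function $s_u^*\xi$ agrees modulo $\mathcal O_C(-\Gamma)$ with a function pulled back from $B$. By (2), it is regular on $D$ near $\rho^{-1}(b)$. Away from $\Delta$ the map $\nu$ is an isomorphism. Hence $s_u=f\nu$ for a $B$-morphism $f:D\to X$.

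**Step 3: $H^1(D,E_f)=0$ when $\deg u$ is large.** Let $S\subset C\times\mathbb P^1\times X$ be the closure of the graph of $\phi$, with projections $q_1,q_2,q_3$. The generic fiber of $q_1$ is $\mathbb P^1_L$. So the $\theta_j$ are rational sections of the vector bundle
$$q_{1*}\bigl(q_3^*T_X\otimes q_2^*\mathcal O(-1)\bigr)$$
on $C$. Let $P$ be an effective divisor on $C$ bounding their poles. It does not depend on $u$. The $\theta_j$ define a homomorphism
$$\bigl(q_2^*\mathcal O(1)\otimes q_1^*\mathcal O_C(-P)\bigr)^{\oplus N}\longrightarrow q_3^*T_X$$
whose image, at every point of $\mathbb P^1_L$, is the kernel of $d\pi$.

Pull this back along $(\mathrm{id},u,s_u):C\to S$ and twist by $\mathcal O_C(-\Gamma)$. We obtain
$$\mathcal L^{\oplus N}\longrightarrow s_u^*T_X(-\Gamma),\qquad \mathcal L=u^*\mathcal O(1)\otimes\mathcal O_C(-P-\Gamma).$$
By (2) we have $\nu_*\mathcal O_C(-\Gamma)\subset\mathcal O_D$. Pushing forward to $D$ and using the projection formula therefore gives
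$$\nu_*\mathcal L^{\oplus N}\longrightarrow f^*T_X\otimes\nu_*\mathcal O_C(-\Gamma)\ \subset\ f^*T_X .$$

At the generic point of $D$, the image of this map is $E_f$. Since $\rho^*T_B$ is torsion free, the image lies in $E_f$ everywhere, and the quotient of $E_f$ by the image has finite support. As $D$ is a curve, the induced map
$$H^1(C,\mathcal L)^{\oplus N}\longrightarrow H^1(D,E_f)$$
is surjective. Its source is zero as soon as
$$\deg u>\deg P+\deg\Gamma+2g(C)-2 .$$
We choose $u$ in Step 2 to satisfy this inequality.

**Step 4: $h^0(D,Q_f)\le r$.** The sheaf $Q_f$ vanishes over $B\setminus\Sigma$, where $\pi$ is smooth. Near the points over $\Sigma$ we may identify $D$ with $C$. There the chain rule $d\mu=d\pi\circ df$ shows that $Q_f$ is a quotient of the cokernel of $d\mu:T_C\to\mu^*T_B$. That cokernel has length $r$.

Steps 3 and 4 together give $\delta(f)\le r$. $\square$

### 2.2. The second construction: equations with many parameters

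**Lemma 2.8.** *Let $\mu:C\to B$ be a cover as in Definition 2.6, and let $\Sigma\subset B$ be a nonempty finite set. Then $C$ has pinchings away from $\Sigma$ that are curves $D\in|M\boxtimes\mathcal O(d)|$ on $B\times\mathbb P^1$, with $d=\deg\mu$ and $h^0(B,M)$ arbitrarily large.*

*Proof.* By $(*)$, there are rational functions $y$ on $C$ of arbitrarily large degree that take distinct finite values at the points of $\mu^{-1}(\Sigma)$ and have nonzero derivative at each of them. Let $D$ be the image of the finite morphism
$$(\mu,y):C\to B\times\mathbb P^1 .$$
This morphism separates points and tangent vectors over $\Sigma$. Hence $C\to D$ is an isomorphism near every point of $D$ over $\Sigma$. Since $\Sigma$ is nonempty, $C\to D$ is birational, and $D$ is a pinching away from $\Sigma$.

Intersecting $D$ with the fibers of the two projections gives $d=\deg\mu$ and $\deg M=\deg y$. By Riemann–Roch, $h^0(B,M)\ge\deg y+1-g(B)$. $\square$

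## 3. Proof of the main theorem

Take $C$, $\Sigma$ and $r$ from Proposition 2.7. By Lemma 2.8, there is a pinching $D\in|M\boxtimes\mathcal O(d)|$ of $C$ away from $\Sigma$ with $h^0(B,M)>r$. Proposition 2.7 provides a $B$-morphism $f:D\to X$ with
$$\delta(f)\le r<h^0(B,M).$$
By Proposition 2.5, $\pi$ has a section. This proves Theorem 1.1. $\square$

*Remark.* The order of the choices matters. The cover $C$ comes first and fixes $r$. The function $y$ comes second and supplies more than $r$ parameters, at the cost of making $D$ very singular. The function $u$ comes last and compensates for those singularities, without changing either $r$ or $D$.

## 4. An example

The proof never shows separately that each fiber of $\pi$ has a reduced component, and it allows $f(D)$ to meet multiple components. The surface considered in [GHS, §4] shows what happens at such a component.

Start with $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,w)$, mapping to the $x$-line $B$. Blow up the origin, and then blow up the node of the resulting fiber. Call this surface $X$. It has a chart with coordinates $(z,w)$ in which $\pi$ is given by
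$$x=zw^2 ,$$
so that the last exceptional curve, $w=0$ in this chart, is a double component of the fiber.

Let $D\subset B\times\mathbb P^1$ be the curve $w^2=x$, and let $f:D\to X$ be its lift, given in the chart by $z=1$. Along $D$ we have $d\pi=w^2\,dz+2w\,dw$, so $Q_f$ has length $1$. The kernel $E_f$ has the section $w\partial_w-2z\partial_z$, so it is a line bundle of nonnegative degree on $D\cong\mathbb P^1$. Thus $\delta(f)=1$. Here $M=\mathcal O(1)$ has two independent sections, and Proposition 2.5 applies.

The family in its proof is
$$w^2+(\alpha+\beta x)w-x=0,\qquad\text{that is,}\qquad x=\frac{w(w+\alpha)}{1-\beta w}.$$
The one obstruction really occurs. For any small deformation of $f$, the function $x$ must remain a unit times a square near $w=0$, and this forces $\alpha=0$. The other parameter is free: when $\alpha=0$, the curve lifts to $X$ by $z=1/(1-\beta w)$.

Now put $\alpha=0$ and $\beta=1/t$. The equation becomes $tw^2+xw-tx=0$, and Hensel's lemma gives the root
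$$w=t-\frac{t^3}{x}+\cdots\ \in\ \mathbb C(x)[[t]].$$
Setting $t=0$ gives the section $w=0$ of $\mathbb P^1\times\mathbb P^1$. Its proper transform in $X$ meets the special fiber on the first exceptional curve, which is reduced.

For every $t\neq0$ the curve is ramified over $x=0$, and accordingly the coefficients of the series have poles there. These poles do no harm, because the limit is taken over the generic point of $B$.

## References

[dJS] A. J. de Jong and J. Starr, *Every rationally connected variety over the function field of a curve has a rational point*, Amer. J. Math. **125** (2003), 567–580.

[DGX] Y.-H. Du, B. Guo and S.-Y. Xie, *Algebraic approximation and Oka maps for rationally connected fibrations*, arXiv:2609.11883.

[GHS] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. **16** (2003), 57–67. Section numbers refer to arXiv:math/0109220.

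[HT] B. Hassett and Yu. Tschinkel, *Weak approximation over function fields*, Invent. Math. **163** (2006), 171–190.

[K1] J. Kollár, *Rational Curves on Algebraic Varieties*, Ergeb. Math. Grenzgeb. (3) **32**, Springer, 1996.

[K2] J. Kollár, *Rationally connected varieties over local fields*, Ann. of Math. **150** (1999), 357–367.

[KMM] J. Kollár, Y. Miyaoka and S. Mori, *Rationally connected varieties*, J. Algebraic Geom. **1** (1992), 429–448.

[M] S. Mori, *Projective manifolds with ample tangent bundles*, Ann. of Math. **110** (1979), 593–606.

[S] J. Starr, *Arithmetic over function fields*, in *Arithmetic Geometry*, Clay Math. Proc. **8**, Amer. Math. Soc., 2009.

[W] P. Wu, *Approximation of sections over real curves*, arXiv:2611.41331.
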